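\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1:}\ }{\hfill$\square$\par\vspace{.1in}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\hw{\widehat{w}}
\def\hl{\widehat{\lambda}}

\begin{document}

\title[The Davenport--Schmidt bounds]
{Lowering the factor two in the Davenport--Schmidt bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

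\begin{abstract}
In this paper, we show that the bounds of Davenport and Schmidt for
uniform approximation to a transcendental real number $\xi$ are not
asymptotically sharp.  We prove that $\hw_n(\xi)\leq 1.999n$ for every
$n$.  We deduce that $\hl_n(\xi)<(2-c)/n$ for large $n$, and that $\xi$
can be approximated by algebraic integers of degree at most $n+1$ with
exponent $(n+1)/(2-c)$, where $c>0$ is absolute.  If $w_n(\xi)\leq 13n$,
the proofs use only the geometry of numbers.  For the remaining $\xi$
they rely on Vojta's height inequality, a proof of which has recently
been announced by OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a transcendental real number.  For every large $X$, the box
principle supplies a nonzero integer polynomial $P$ of degree at most $n$
and height at most $X$ with $|P(\xi)|\ll X^{-n}$.  It also supplies a
positive integer $q\leq X$ for which $q\xi,\ldots,q\xi^n$ all lie within
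$O(X^{-1/n})$ of integers.  The uniform exponents $\hw_n(\xi)$ and
$\hl_n(\xi)$ are the best exponents which can replace $n$ and $1/n$ in
these statements.  (See Definition~\ref{exponents}.)  In 1969, Davenport
and Schmidt \cite{DS} proved that the box principle is never wrong by
much more than a factor of two:
\[\hw_n(\xi)\leq 2n-1,\qquad \hl_n(\xi)\leq 1/\lfloor n/2\rfloor.\]
From the second bound they deduced that $\xi$ can be approximated by
algebraic integers of degree at most $d$ with exponent roughly $d/2$.

It has remained an open problem whether this factor of two can be lowered
(see the discussion in section~2.1 of \cite{BS}).  The bounds have been
refined by Laurent \cite{La}, by Bugeaud and Schleischitz \cite{BuS}, and
by others, but only in their lower order terms.  For large $n$, the best
results in the literature are
\[\hw_n(\xi)\leq 2n-\tfrac13n^{1/3},\qquad
\hl_n(\xi)\leq\frac{1}{n/2+a\sqrt n+1/3}\]
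with $a>0$ constant, due to Po\"els \cite{Po} and to Po\"els and Roy
\cite{PR}, respectively.  In Wirsing's problem, where the approximations
are arbitrary algebraic numbers, the corresponding barrier was passed by
Badziahin and Schleischitz \cite{BS}, and their constant was raised by
Po\"els \cite{Po2}.  Those results do not cover the uniform exponents or
algebraic integers.

In this paper, we lower the factor of two in all three of the theorems of
Davenport and Schmidt.  We prove that $\hw_n(\xi)\leq 1.999n$ for all $n$
and $\xi$ (see Theorem~\ref{main}).  It follows that
$\hl_n(\xi)<(2-10^{-7})/n$ for $n\geq 10^4$, and that $\xi$ can be
approximated by algebraic integers of degree at most $d$ with exponent
$d/(2-10^{-7})$ for $d>10^4$ (see Corollaries~\ref{simultaneous} and
\ref{integers}).  These results depend on Vojta's height inequality with
truncated counting function, which was conjectured in \cite{Vo} and
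appears as Theorem~A of the recent preprint \cite{OAI}.  We quote it as
Theorem~\ref{vojta} and use it once, as a black box.  A reader who
prefers not to rely on \cite{OAI} should take our results to be
conditional on that inequality when the ordinary exponent $w_n(\xi)$
exceeds $13n$.

The proof has two parts.  If $\hw_n(\xi)$ is close to $2n$, then there
are many pairs of polynomials which are small at $\xi$ and have an
unusually small resultant.  We show that any two such pairs of comparable
heights are related by a matrix of polynomials of very low degree (see
Theorem~\ref{syzygy}), whose determinant is again small at $\xi$.  From
this we obtain a polynomial of large degree and small height, and another
of small degree and large height, for which Liouville's inequality is
nearly an equality (see Theorem~\ref{pairs}).  We then show that no such
polynomials exist, by applying Vojta's inequality to the base of a family
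of hyperelliptic curves (see Theorem~\ref{resultant}).

The last section records what we can prove without Vojta's inequality,
and describes the limits of the method.

\section{Syzygies}

Throughout, $\xi$ is a transcendental real number and $\epsilon=10^{-3}$.
For $P\in\Z[x]$, let $H(P)$ be the largest absolute value of a
coefficient of $P$.  If $P\neq0$, let $h(P)\geq 0$ be the logarithm of
its Mahler measure, which we call its height, and put
\[v(P)=h(P)-\log|P(\xi)|.\]
Both $h$ and $v$ are additive on products, and $h(P)=\log H(P)+O(1)$ in
bounded degree.  ``Irreducible'' means nonconstant and irreducible in
$\Z[x]$, and ``coprime'' means coprime in $\Q[x]$.  Notice that if $Q$ is
irreducible and $h(P)<h(Q)$, then $P$ and $Q$ are coprime.  In this
section, implied constants and the meaning of ``large'' depend only on
$n$ and $\xi$.

We will use the classical estimate for the Sylvester determinant
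(\cite{DS}; see also Lemma~4.1 of \cite{Po}).  It is trivial if $P$ or
$Q$ is constant.

\begin{lem}\label{liouville}
If $P,Q\in\Z[x]$ are nonzero and coprime, of degrees $p,q\leq n$, then
\[0\leq\log|\Res(P,Q)|\leq qh(P)+ph(Q)-\min\{v(P),v(Q)\}+O(1).\]
\end{lem}

Our first theorem says that if this estimate is nearly sharp for one pair
of polynomials, then any third small polynomial of comparable height is
almost a combination of the two.  The determinants in the proof are
generalized resultants, as in \cite{Po}.

\begin{thm}\label{syzygy}
Let $r$ be large, and let $r\leq s\leq 5r/3$.  Let $A,B,G\in\Z[x]$ be
nonzero polynomials of degree at most $n$, with $A$ irreducible.  Assume
that
\[h(B)<h(A)=r,\qquad h(G)\leq s,\qquad v(A),v(B),v(G)\geq(2-\epsilon)nr.\]
Then there are $U,V,W\in\Z[x]$ of degree at most $3.5\epsilon n$ such
that $W\neq0$, $WG=UA+VB$, and
\[H(W)\ll e^{\epsilon r},\qquad H(U),H(V)\ll e^{s-r+\epsilon r}.\]
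\end{thm}

\begin{pf}
By a syzygy we mean a triple $\sigma=(U,V,W)\in\Z[x]^3$ with $WG=UA+VB$.
For a nonzero syzygy, put
\[y(\sigma)=\log\max\{e^{r-s}H(U),\,e^{r-s}H(V),\,H(W)\}.\]
If $W=0$, then $V$ is a nonzero multiple of $A$, and so
\begin{equation}\label{koszul}
y(\sigma)\geq 2r-s-O(1)\geq r/3-O(1).
\end{equation}
In particular, $y(\sigma)\geq0$ for every nonzero syzygy.

Let $m\leq n$ be the largest of the degrees of $A$, $B$, and $G$, and let
$\Pi_j$ be the Euclidean space of real polynomials of degree less than
$j$.  Define $\Phi\colon\Pi_m^3\to\Pi_{2m}$ by
\[\Phi(p_1,p_2,p_3)=e^{-r}Ap_1+e^{-r}Bp_2-e^{-s}Gp_3.\]
This map is onto.  Indeed, after dividing an element of $\Pi_{2m}$ by one
of $A$, $B$, $G$ which has degree $m$, we may write the remainder as
$p_1A+p_2B$ with $\deg p_2<\deg A$, and then $\deg p_1<m$.

The matrix of $\Phi$ has bounded entries, and the composition of $\Phi$
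with evaluation at $\xi$ has norm $O(e^{-(2-\epsilon)nr})$.  A row
operation therefore shows that every maximal minor of $\Phi$ is
$O(e^{-(2-\epsilon)nr})$.  Let $\Gamma\subset\Pi_m^3$ be the lattice of
triples $(e^rU,e^rV,e^sW)$ with $U,V,W$ integral.  Then $\Phi(\Gamma)$ is
a lattice of integer polynomials, so its covolume is at least one, and
$\Gamma\cap\ker\Phi$ has rank $m$.  We have
\[\covol(\Gamma\cap\ker\Phi)\covol(\Phi(\Gamma))
=\covol(\Gamma)\det(\Phi\Phi^t)^{1/2}\ll e^{m(2r+s)-(2-\epsilon)nr}.\]
By Minkowski's second theorem, and since $n\geq m$, there are syzygies
$\sigma_1,\ldots,\sigma_m\in\Pi_m^3$, linearly independent over $\Q$,
such that
\begin{equation}\label{minkowski}
y(\sigma_1)+\cdots+y(\sigma_m)\leq\epsilon mr+O(1).
\end{equation}

Take a $\sigma_i$ with $y(\sigma_i)$ minimal, and divide it by the
greatest common divisor of its entries.  The result is a syzygy
$\sigma=(U,V,W)$ with $y(\sigma)\leq\epsilon r+O(1)$.  This gives the
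required height bounds, and $W\neq0$ by \eqref{koszul}.

Let $\mu$ be the largest degree of an entry of $\sigma$.  The entries
have no common factor, so the $\Q(x)$-multiples of $\sigma$ in $\Pi_m^3$
form a vector space of dimension $m-\mu$ over $\Q$.  Thus, at least $\mu$
of the syzygies $\sigma_i=(U_i,V_i,W_i)$ are not such multiples.  For
each of them, $W\sigma_i-W_i\sigma$ is a nonzero syzygy whose last entry
is zero, so \eqref{koszul} gives $y(\sigma_i)+y(\sigma)\geq r/3-O(1)$.
Now \eqref{minkowski} yields
\[\mu(1/3-\epsilon)r\leq\epsilon nr+O(1),\]
and hence $\mu\leq3.5\epsilon n$ for large $r$.
\end{pf}

We now define the exponents to which we will apply this theorem.

\begin{dfn}\label{exponents}
The exponent $\hw_n(\xi)$ (respectively $w_n(\xi)$) is the supremum of
the real numbers $w$ such that for all large $X$ (respectively, for
arbitrarily large $X$) there is a nonzero $P\in\Z[x]$ with
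\[\deg P\leq n,\qquad H(P)\leq X,\qquad |P(\xi)|\leq X^{-w}.\]
The exponent $\hl_n(\xi)$ is the supremum of the real numbers $\lambda$
such that for all large $X$ there are integers $x_0,\ldots,x_n$ with
$1\leq x_0\leq X$ and $|x_0\xi^j-x_j|\leq X^{-\lambda}$ for all $j$.
\end{dfn}

\begin{thm}\label{pairs}
Assume that $\hw_n(\xi)>1.999n$.  Then $n>1000$ and $w_n(\xi)\geq26n$.
Moreover, there are coprime irreducible polynomials $R$ and $Q$, with
$h(Q)$ arbitrarily large, such that
\[0.999n\leq\deg R\leq n,\qquad \deg Q\leq0.007n,\]
\[h(R)\leq0.038h(Q),\qquad \log|\Res(R,Q)|\leq0.027nh(Q).\]
\end{thm}

\begin{pf}
The bound $\hw_n(\xi)\leq2n-1$ gives $n>1000$.  Put $w=(2-\epsilon)n$,
and fix $w'$ with $w<w'<\hw_n(\xi)$.  For every large real number $t$, we
can choose a nonzero $P_t\in\Z[x]$ of degree at most $n$ with
\[h(P_t)<t,\qquad v(P_t)\geq w't.\]
Call a polynomial $R$ {\em good} if it is irreducible, has degree at most
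$n$, and satisfies $v(R)\geq wh(R)$.  Our first claim is essentially
contained in section~5 of \cite{Po}.

\begin{clm}\label{factor}
Every good polynomial of large height has degree at least
$(1-\epsilon)n$.  For large $t$, we can write $P_t=R_tC_t$, where $R_t$
is good, $h(R_t)\to\infty$ as $t\to\infty$, $\deg C_t\leq\epsilon n$, and
$v(R_t)\geq(1-2\epsilon)nt-O(1)$.
\end{clm}

\begin{pf}[Proof of claim]
Let $Q$ be irreducible, of degree $d<(1-\epsilon)n$ and large height $t$.
Since $Q$ and $P_t$ are coprime, Lemma~\ref{liouville} gives
$\min\{v(Q),w't\}\leq(n+d)t+O(1)$.  But $n+d<w$, so
\begin{equation}\label{lowdegree}
v(Q)\leq(n+d)h(Q)+O(1).
\end{equation}
This proves the first assertion.  After enlarging the constant,
\eqref{lowdegree} also holds for the finitely many $Q$ of small height.

Fix any $T$.  The good factors of $P_t$ of height at most $T$ contribute
a bounded amount to $v(P_t)$.  The content of $P_t$ and the irreducible
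factors which are not good contribute at most $wt$.  Since $w'>w$, it
follows that $P_t$ has a good factor of height greater than $T$ once $t$
is large enough.  Let $R_t$ be a good factor of greatest height.  Then
$C_t$ has degree at most $\epsilon n$, and \eqref{lowdegree}, applied to
its factors, gives $v(C_t)\leq(1+\epsilon)nt+O(1)$.  The bound on
$v(R_t)$ follows.
\end{pf}

The main step is to show that every good polynomial is accompanied by a
small polynomial of very low degree.

\begin{clm}\label{companion}
Let $R$ be a good polynomial of large height $s$.  Then there are a
nonzero $\Delta\in\Z[x]$ and a real number $u\in[s/5,s]$ such that
\[\deg\Delta\leq7\epsilon n,\qquad h(\Delta)\leq u,\qquad
v(\Delta)\geq(1-25\epsilon)nu.\]
\end{clm}

\begin{pf}[Proof of claim]
There are two cases.

\vspace{.1in}
\noindent
Case (1): No good polynomial has height in $[0.6s,0.9s]$.

Let $R^+$ be a good polynomial whose height $t$ is least among the
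heights exceeding $0.9s$, so that $t\leq s$.  Since $h(R_t)<t$, we have
$h(R_t)<0.6s<2t/3$.  Put $u=t-h(R_t)$, so that $0.3s<t/3<u\leq s$.  By
Lemma~\ref{liouville},
\[\min\{v(R_t),v(R^+)\}\leq n(2t-u)+O(1).\]
The right side is less than $wt\leq v(R^+)$, so it is an upper bound for
$v(R_t)$.  Therefore
\[v(C_t)\geq nu-\epsilon nt-O(1)\geq(1-4\epsilon)nu.\]
Since $h(C_t)<u$, we may take $\Delta=C_t$.

\vspace{.1in}
\noindent
Case (2): There is a good polynomial $A$ of height $r\in[0.6s,0.9s]$.

Put $B=P_r$, $G_1=R$, and $G_2=P_s$.  Theorem~\ref{syzygy} gives
relations $W_iG_i=U_iA+V_iB$ for $i=1,2$.  As in the theory of linkage of
complete intersections, we consider the determinant
$\Delta=U_1V_2-U_2V_1$.  It has degree at most $7\epsilon n$, and it
satisfies
\begin{equation}\label{cramer}
\begin{split}
\Delta A&=V_2W_1G_1-V_1W_2G_2,\\
\Delta B&=U_1W_2G_2-U_2W_1G_1.
\end{split}
\end{equation}
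The irreducible polynomial $G_1$ does not divide $G_2$, and its degree is
larger than those of $U_1$, $V_1$, and $W_2$.  Thus, if $\Delta=0$, then
$U_1=V_1=0$, which is impossible because $W_1\neq0$.  Hence
$\Delta\neq0$.

Put $u=2(s-r)+2\epsilon s$, which lies in $[s/5,s]$.  Then
\[h(\Delta)\leq2(s-r)+2\epsilon r+O(1)\leq u.\]
At $\xi$, the right sides of \eqref{cramer} are
$O(e^{s-r+2\epsilon r}e^{s-ws})$.  On the other hand,
Lemma~\ref{liouville} shows that $\max\{|A(\xi)|,|B(\xi)|\}\gg e^{-2nr}$.
For large $s$ we deduce that
\[v(\Delta)\geq-\log|\Delta(\xi)|\geq ws-2nr-2s=nu-3\epsilon ns-2s.\]
Since $\epsilon n>1$ and $s\leq5u$, this is at least $(1-25\epsilon)nu$.
\end{pf}

We now finish the proof of Theorem~\ref{pairs}.  There are good
polynomials of arbitrarily large height.  If we factor the corresponding
polynomials $\Delta$ and argue as in the proof of Claim~\ref{factor}, we
find irreducible polynomials $Q$ of arbitrarily large height with
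\[\deg Q\leq0.007n,\qquad v(Q)\geq0.974nh(Q).\]
Choose one, and put $t=h(Q)$, $R=R_t$, and $s=h(R)<t$.  Then $R$ and $Q$
are coprime, $s$ is large, $\deg R\geq0.999n$, and $v(R)\geq0.997nt$.

Apply Claim~\ref{companion} again, this time to $R$.  The resulting
$\Delta$ has height at most $s<t$, so it is coprime to $Q$, and
\[\min\{v(\Delta),v(Q)\}\leq0.007n(s+t)+O(1).\]
The right side is less than $v(Q)$, so it bounds $v(\Delta)$.  Since
$v(\Delta)\geq0.195ns$, we get $0.188s\leq0.007t+O(1)$, and so
$s\leq0.038t$.  It follows that
\[-\log|R(\xi)|=v(R)-s\geq26ns,\]
which proves that $w_n(\xi)\geq26n$.  Finally, Lemma~\ref{liouville}
gives
\[\log|\Res(R,Q)|\leq0.007ns+nt-0.974nt+O(1)\leq0.027nt,\]
as required.
\end{pf}

\section{Resultants}

Our next task is to show that the resultants in Theorem~\ref{pairs} are
impossibly small.  For a fixed $R$, this would follow from the Subspace
Theorem, and Evertse \cite{Ev} has given lower bounds for resultants when
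both polynomials vary but their splitting field is fixed.  In our
situation the field varies too, and we use Vojta's inequality instead.

Heights of points are absolute and logarithmic.  Let $Z$ be a projective
variety over a number field $k$, let $B$ be a reduced divisor on $Z$, and
let $S$ be a finite set of places containing the archimedean ones.  Fix a
model of $Z$ over the $S$-integers.  For $z\in Z(k)$ not on $B$, put
\[N^{(1)}_S(B,z)=\frac1{[k:\Q]}\sum\log\#(\O_k/\mathfrak p),\]
where the sum is over the primes $\mathfrak p\notin S$ at which $z$ meets
the closure of $B$.  A sequence of points is {\em $B$-integral} if, for
some $S$, this sum is empty for all of its terms.

The following statement is the case of rational points in Conjecture~2.3
of \cite{Vo}, and in Theorem~A of \cite{OAI}.  (See also Theorem~2.2 of
\cite{JOP} for the statement.)

\begin{thm}[Vojta's inequality]\label{vojta}
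Assume that $Z$ is smooth and that $B$ has simple normal crossings.  Let
$A$ be an ample divisor, and let $\eta>0$.  Then for all $z\in Z(k)$
outside some proper closed subset,
\[h_{K_Z+B}(z)\leq N^{(1)}_S(B,z)+\eta h_A(z)+O(1).\]
\end{thm}

We will need a version of this inequality for the whole tangent bundle,
rather than for its determinant.

\begin{dfn}\label{degree}
Let $Y$ be a smooth, projective, geometrically irreducible variety over a
number field $k\subset\C$.  A sequence $\{y_i\}\subset Y(k)$ is {\em
generic} if every proper closed subset of $Y$ contains only finitely many
of its terms.  Given a generic sequence, let $\ell_i\to\infty$ be real
numbers with $h_A(y_i)=O(\ell_i)$ for an ample divisor $A$.  After
passing to a subsequence, we define the {\em degree} of a divisor $L$ on
$Y_{\bar k}$ to be
\[\deg L=\lim_{i\to\infty}h_L(y_i)/\ell_i.\]
\end{dfn}

By the standard properties of heights (\cite{HS}, Theorem~B.3.2), the
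ratios are bounded, they tend to zero if $L$ is numerically trivial, and
their limit points are nonnegative if $L$ is effective.  Thus, one
subsequence serves for all $L$, and $\deg$ is a linear function on the
N\'eron--Severi group of $Y_{\bar k}$, which is also that of $Y_\C$.  It
is nonnegative on the pseudo-effective cone; in other words, it is a
movable curve class.  The degree of a coherent sheaf on $Y_\C$ is the
degree of its first Chern class.  For slopes defined by a movable class,
Harder--Narasimhan filtrations exist, and minimal slopes add under tensor
products modulo torsion (\cite{GKP}, sections~2 and~4).

We also need a theorem of Campana and P\u aun (\cite{CP}, Theorem~1.1).
It states that a foliation on a complex projective manifold whose minimal
slope with respect to some movable class is positive has algebraic
leaves.  Such a foliation is therefore the tangent sheaf to the fibres of
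a dominant rational map.

\begin{thm}\label{tangent}
In the situation of Definition~\ref{degree}, assume that $\{y_i\}$ is
$D$-integral, where $D$ is a simple normal crossings divisor on $Y$.
Then every coherent quotient of $\cT=T_{Y_\C}(-\log D)$ has nonnegative
degree.
\end{thm}

\begin{pf}
Torsion sheaves have nonnegative degree, so if the theorem is false, then
the Harder--Narasimhan filtration of $\cT$ has a negative slope.  Let
$\cF\subset\cT$ be the part of the filtration with positive slopes, which
may be zero.  Then $\cT/\cF$ has rank $r\geq1$ and negative degree, and
it has no subsheaf of positive slope.

The Lie bracket induces a linear map $\cF\otimes\cF\to\cT/\cF$, which
vanishes by comparison of slopes.  If $\cF\neq0$, then its saturation in
$T_{Y_\C}$ is a foliation, and it still has positive minimal slope.  By
the theorem of Campana and P\u aun, it is tangent to the fibres of a
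dominant rational map $\pi\colon Y\dashrightarrow Z$ with $\dim Z=r$.  If
$\cF=0$, let $\pi$ be the identity.  The filtration is unique, so $\cF$
is invariant under $\mathrm{Aut}(\C/\bar k)$.  Thus $\cF$ and its field
of first integrals are defined over $\bar k$, and after enlarging $k$ we
may assume that all our constructions are defined over $k$.

Let $\cM$ be the dual of $\det(\cT/\cF)$.  This is a line bundle of
positive degree, and it has a map to $\Omega_Y^r(\log D)$ whose image is
generically $\pi^*\Omega^r_Z$.  We will obtain a contradiction by showing
that $\deg\cM\leq0$.  To do so, we choose a model of $\pi$ as in
Campana's treatment of Bogomolov sheaves \cite{Ca}.

By the flattening theorem \cite{RG}, we may choose $Z$ projective so that
the closure of the graph of $\pi$ in $Y\times Z$ is flat over $Z$.  This
property survives any further birational base change.  After resolving
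the singularities of $Z$ and of the complement of a small enough open
subset, and normalizing the graph, we obtain a smooth projective $Z$, a
simple normal crossings divisor $B$ on $Z$, a normal projective variety
$Y_1$, a birational morphism $\nu\colon Y_1\to Y$, and an equidimensional
morphism $\pi\colon Y_1\to Z$.  By generic smoothness, we can arrange
that every prime divisor $E\not\subset\pi^{-1}(B)$ has the following two
properties: $\pi$ is smooth at the generic point of $E$, and if
$E\subset\nu^{-1}(D)$, then $E$ dominates $Z$.

\begin{clm}\label{effective}
There is an effective Cartier divisor $G$ on $Y_1$ such that
$\nu^*\cM\otimes\O(G)\cong\pi^*\O(K_Z+B)$ and
$\pi^{-1}(B)\subset\mathrm{Supp}(G)\cup\nu^{-1}(D)$.
\end{clm}

\begin{pf}[Proof of claim]
Let $\omega$ be a local generator of $\O(K_Z+B)$.  A local generator of
$\nu^*\cM$ maps to an $r$-form $f\pi^*\omega$, and the rational functions
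$f$ define a Cartier divisor $G$ in the correct class.  Let $E$ be a
prime divisor on $Y_1$.  Along $E$, the form $f\pi^*\omega$ has at worst
a logarithmic pole, and it is regular unless $E\subset\nu^{-1}(D)$.

If $E\subset\pi^{-1}(B)$, then $E$ dominates a component of $B$, because
$\pi$ is equidimensional.  Hence $\pi^*\omega$ has a logarithmic pole
along $E$ with nonzero residue.  It follows that $\ord_Ef\geq0$, and that
$\ord_Ef\geq1$ unless $E\subset\nu^{-1}(D)$.

If $E$ lies in neither $\pi^{-1}(B)$ nor $\nu^{-1}(D)$, then
$\pi^*\omega$ is regular and nonvanishing at the generic point of $E$, so
$\ord_Ef\geq0$.  In the remaining case, $E$ dominates $Z$, so
$\pi^*\omega$ restricts to a nonzero form on $E$.  The product of a
logarithmic form with a function vanishing on $E$ restricts to zero on
$E$, so again $\ord_Ef\geq0$.  Since $Y_1$ is normal, the claim follows.
\end{pf}

All but finitely many $y_i$ lift to points of $Y_1$ outside $G$ and
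$\pi^{-1}(B)$, and the points $z_i=\pi(y_i)$ form a generic sequence on
$Z$.  Take $S$ so large that the inclusion in Claim~\ref{effective} holds
on models over the $S$-integers, and that no $y_i$ meets $D$ outside $S$.
Then $y_i$ meets $G$ at every prime outside $S$ at which $z_i$ meets $B$.
Hence $h_G(y_i)\geq N^{(1)}_S(B,z_i)-O(1)$.  For large $i$,
Theorem~\ref{vojta} now gives
\[h_{\cM}(y_i)=h_{K_Z+B}(z_i)-h_G(y_i)+O(1)\leq\eta h_A(z_i)+O(1).\]
The pullback to $Y_1$ of an ample divisor on $Y$ is big, so
$h_A(z_i)=O(\ell_i)$.  Since $\eta$ is arbitrary, we get $\deg\cM\leq0$.
\end{pf}

We can now bound resultants from below.  The argument is modelled on the
proof of the Arakelov inequality over function fields (see \cite{Fa} and
\cite{Zu}), with Theorem~\ref{tangent} taking the place of a bound on the
genus of the base curve.

\begin{thm}\label{resultant}
Let $R,Q\in\Z[x]$ be primitive polynomials of degrees $a,b\geq1$, and
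assume that $RQ$ has no repeated root.  Then
\[\frac{a+b-2}{4}\bigl(h(R)+h(Q)\bigr)\leq
2ah(R)+4bh(Q)+2\log|\Res(R,Q)|+O(1),\]
where the implied constant depends only on $a$ and $b$.
\end{thm}

\begin{pf}
The case $a+b=2$ is trivial.  We will show that if $a+b=2g+2\geq4$, and
if $R$ and $Q$ are primitive integral binary forms of degrees $a$ and $b$
with squarefree product, then
\begin{multline}\label{forms}
\left(\frac g2-\frac14\right)\bigl(h(R)+h(Q)\bigr)\\
\leq(2a-2)h(R)+(4b-4)h(Q)+2\log|\Res(R,Q)|+O(1).
\end{multline}
This implies the theorem when $a+b$ is even.  When $a+b$ is odd, we
regard $Q$ as a form of degree $b+1$.  This multiplies the resultant, up
to sign, by the leading coefficient of $R$, which is at most $e^{h(R)}$
in absolute value, and the theorem follows again.

Assume that \eqref{forms} is false.  Then there is an infinite sequence
of distinct integral points $y_i=(R_i,Q_i)$ of $\mathbb A^{a+b+2}$ which
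violate it with the term $O(1)$ omitted.  Put $\ell_i=h(R_i)+h(Q_i)$.  As
in other applications of Vojta's inequality to approximation (compare
section~4 of \cite{Mc}), we dispose of exceptional sets by Noetherian
induction: let $Y_0$ be a minimal closed subset containing infinitely
many $y_i$, and discard the other terms.  Then $Y_0$ is geometrically
irreducible, of positive dimension, and defined over $\Q$, and our
sequence is generic on $Y_0$.

Let $Y$ be a resolution of the closure of $Y_0$ in $\P^{a+b+2}$.  We
choose it so that the reduced preimage $D$ of the hyperplane at infinity
has simple normal crossings, and so that the maps to $\P^a$, $\P^b$, and
$\P^1$ given by $R$, $Q$, and $\Res(R,Q)$ are morphisms.  Apart from
finitely many terms, the $y_i$ lift to a generic $D$-integral sequence on
$Y$.  The hyperplane class of $\P^{a+b+2}$ is big on $Y$, and its height
at $y_i$ is at most $\ell_i+O(1)$, so Definition~\ref{degree} applies.

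Let $L_R$ and $L_Q$ be the pullbacks of the hyperplane classes of $\P^a$
and $\P^b$, let $L=L_R+L_Q$, and let $N$ be the divisor of zeros of the
function $\Res(R,Q)$.  Then
\[\deg L=1,\qquad \deg N=\lim\log|\Res(R_i,Q_i)|/\ell_i.\]
To reach a contradiction, it therefore suffices to prove that
\begin{equation}\label{goal}
g/2\leq(2a-2)\deg L_R+(4b-4)\deg L_Q+2\deg N.
\end{equation}

From now on we work over $\C$, and we rescale $R$ and $Q$ locally on $Y$
so that the coefficients of each are regular functions with no common
zero.  Then $F=RQ$ is a local generator of $\O(-L)$.  Outside $D$, the
original forms are regular multiples of the rescaled ones, so the
rescaled resultant vanishes there to order at most that of $N$.

Let $V$ be the space of complex binary forms of degree $g-1$, which has
dimension $g$.  Choose an affine coordinate $x$ on $\P^1$, by a
substitution in $SL_2(\C)$, so that $\infty$ is not a root of $F$, and
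write $'$ for $d/dx$.  For a rational vector field $\tau$ on $Y$ and
$p,q\in V\otimes\C(Y)$, define
\[\theta(\tau,p,q)=\sum_{F(\alpha)=0}
\frac{\tau(\alpha)p(\alpha)q(\alpha)}{F'(\alpha)}\in\C(Y),\]
where the derivation $\tau$ is extended to the splitting field of $F$.
Each term pairs the tangent vector $\tau(\alpha)$ with the polar part of
the quadratic differential $pq\,dx^2/F$ at $\alpha$, so $\theta$ does not
depend on the choice of $x$.  The product $\theta(\tau,p,q)F$ does not
depend on the scaling of $F$, and so it is a rational section of
$\O(-L)$.

We first control the poles of $\theta$.  For each prime divisor $E$ on
$Y$, with local ring $\O_E$, choose $x$ so that the leading coefficients
of $R$ and $Q$ are units of $\O_E$.  Define an ideal of $\O_E[x]$ by
\[I_E=\begin{cases}(R,R')(Q,Q')&\text{if }E\subset D,\\
(F,F')&\text{if }E\not\subset D.\end{cases}\]
In both cases, $I_E\subset(R,R')(Q,Q')$.  Let $\cP\subset V\otimes\O_Y$
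be the sheaf of sections which lie in $I_E$ for every $E$.

The ideal $(F,F')$ has colength
\[\ord_E\disc F=\ord_E\disc R+\ord_E\disc Q+2\ord_E\Res(R,Q).\]
The quotient $(R,R')/(R,R')(Q,Q')$ is a module over $\O_E[x]/(Q,Q')$ with
two generators, so $(R,R')(Q,Q')$ has colength at most
$\ord_E\disc R+2\ord_E\disc Q$.  The two discriminants are nonzero
sections of $(2a-2)L_R$ and $(2b-2)L_Q$.  Thus, $\cP$ is coherent of rank
$g$, and
\begin{equation}\label{index}
-\deg\cP\leq(2a-2)\deg L_R+(4b-4)\deg L_Q+2\deg N.
\end{equation}

\begin{clm}\label{regular}
If $\tau$, $p$, and $q$ are local sections of $\cT=T_Y(-\log D)$, $\cP$,
and $V\otimes\O_Y$, respectively, then $\theta(\tau,p,q)$ is regular.
\end{clm}

\begin{pf}[Proof of claim]
It is enough to check this along each prime divisor $E$.  For
$\phi\in\O_E[x]$, put
\[\Theta(\phi)=\sum_{F(\alpha)=0}\tau(\alpha)\res_{x=\alpha}(\phi\,dx/F).\]
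Since $\theta(\tau,p,q)=\Theta(pq)$, it suffices to show that
$\Theta(I_E)\subset\O_E$.  Let $\psi\in\O_E[x]$, and note that
$\Theta(\psi F)=0$.

If $E\not\subset D$, then $\Theta(\psi F')=\sum\tau(\alpha)\psi(\alpha)$
is an $\O_E$-linear combination of the derivatives $\tau(\sum\alpha^j)$
of the power sums of the roots.  These all lie in $\O_E$.

If $E\subset D$, extend the valuation of $\O_E$ to the splitting field of
$F$.  The roots of $F$ are integral.  In characteristic zero, logarithmic
vector fields lift to logarithmic vector fields on finite covers, in
codimension one, so $\tau(z)/z$ is integral for every nonzero $z$ in the
splitting field.  It follows that
$\Theta(\psi R'Q)=\sum_{R(\alpha)=0}\tau(\alpha)\psi(\alpha)$ is
integral, and likewise $\Theta(\psi RQ')$.  Finally, $R'Q'/F$ is the sum
of $1/((x-\alpha)(x-\beta))$ over the roots $\alpha$ of $R$ and $\beta$
of $Q$, and so
\[\Theta(\psi R'Q')=\sum_{\alpha,\beta}\left(
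\frac{\tau(\alpha-\beta)}{\alpha-\beta}\,\psi(\alpha)
+\tau(\beta)\,\frac{\psi(\alpha)-\psi(\beta)}{\alpha-\beta}\right).\]
Every term of this sum is integral.
\end{pf}

Let $\cK\subset\cP$ be the sheaf of sections $p$ with
$\theta(\tau,p,q)=0$ for all $\tau$ and $q$, and let $j$ be its rank.  By
Claim~\ref{regular}, the pairing $\theta F$ defines a map
\[\cT\otimes V\longrightarrow\mathcal Hom(\cP/\cK,\O(-L)),\]
which is generically onto by the definition of $\cK$.  Its image is
filtered by quotients of $\cT$, so it has nonnegative degree by
Theorem~\ref{tangent}.  The same is then true of the target, which means
that
\begin{equation}\label{image}
g-j\leq\deg\cK-\deg\cP.
\end{equation}

\begin{clm}\label{kernel}
We have $\deg\cK\leq-j/2$.
\end{clm}

\begin{pf}[Proof of claim]
We may assume that $j>0$.  Let $Y^\circ$ be a dense Zariski open set on
which $\disc F$ does not vanish and $\cK$ is a subbundle of
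$V\otimes\O_Y$.  Locally on $Y^\circ$, the curves $y^2=F(x)$ form a
smooth family of genus $g$, and $p\mapsto p\,dx/y$ identifies
$V\otimes\O_Y$ with its Hodge bundle.  Up to a constant, the Hodge metric
is
\[\|p\|^2=\int_\C|p|^2/|F|,\]
where the integral is with respect to Lebesgue measure.

Modulo holomorphic differentials, the Gauss--Manin derivative of
$p\,dx/y$ along $\tau$ is represented by
\[\frac12\sum_{F(\alpha)=0}\frac{\tau(\alpha)}{x-\alpha}\cdot
\frac{p\,dx}{y}.\]
A residue calculation in the local parameters $\sqrt{x-\alpha}$ shows
that its cup product with $q\,dx/y$ is a nonzero constant times
$\theta(\tau,p,q)$.  Thus, $\cK$ lies in the kernel of the
Kodaira--Spencer map.  By Griffiths' formula \cite{Gr}, the curvature
form of the Hodge bundle vanishes on this kernel, and curvature decreases
in subbundles (compare \cite{Zu}).  Hence, if $\sigma$ is a local
generator of $\det\cK$, then $\varphi=\log\|\sigma\|$ is
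plurisubharmonic on $Y^\circ$.  Replacing $F$ by $uF$ multiplies
$\|\sigma\|$ by $|u|^{-j/2}$.  The functions $\varphi$ therefore define a
metric of seminegative curvature on the $\Q$-line bundle
$\det\cK\otimes\O(jL/2)$ over $Y^\circ$.

We next show that $\varphi$ extends across a general point of each prime
divisor $E$ outside $Y^\circ$.  Let $z$ be a local equation for $E$.  We
may take $\sigma=p_1\wedge\cdots\wedge p_j$, where each $p_i$ lies in
$I_E\subset(R,R')(Q,Q')$.  Near our point, the roots of $F$ stay in a
fixed disc $|x|\leq\rho$.  For $|x|\geq2\rho$ we have
$|p_i|^2/|F|\ll|x|^{-4}$, and for $|x|\leq2\rho$ we have
\[\frac{|p_i|^2}{|F|}\ll\frac{|p_i|}{|F|}\ll
\biggl(1+\sum_{R(\alpha)=0}\frac1{|x-\alpha|}\biggr)
\biggl(1+\sum_{Q(\beta)=0}\frac1{|x-\beta|}\biggr).\]
The integral of $1/(|x-\alpha||x-\beta|)$ over this disc is
$O(1+|\log|\alpha-\beta||)$, and $|\alpha-\beta|\gg|\Res(R,Q)|$, which is
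bounded below by a power of $|z|$.  Hence $\|p_i\|^2\ll\log(1/|z|)$, and
so $\varphi\leq O(\log\log(1/|z|))$ for small $z$.

It follows that $\varphi+\eta\log|z|$ extends plurisubharmonically across
$E$ for every $\eta>0$.  The maximum principle on discs transverse to $E$
then bounds $\varphi$ from above, so $\varphi$ itself extends.
Plurisubharmonic functions also extend across analytic sets of
codimension at least two, so our metric extends to a singular metric of
seminegative curvature on all of $Y$.  Thus $-c_1(\cK)-jL/2$ is
pseudo-effective, and its degree is nonnegative.
\end{pf}

Claim~\ref{kernel} and \eqref{image} give $g/2\leq g-j/2\leq-\deg\cP$.
Together with \eqref{index}, this proves \eqref{goal}, and with it
Theorem~\ref{resultant}.
\end{pf}

\section{Uniform Exponents}

It only remains to put the two halves together.

\begin{thm}\label{main}
For every transcendental real number $\xi$ and every $n\geq1$, we have
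$\hw_n(\xi)\leq1.999n$.
\end{thm}

\begin{pf}
If not, then $n>1000$, and we may apply Theorem~\ref{resultant} to the
polynomials $R$ and $Q$ of Theorem~\ref{pairs}.  Their degrees take only
finitely many values, and $(a+b-2)/4\geq0.249n$.  Writing $t=h(Q)$, we
obtain
\[0.249nt\leq(0.076+0.028+0.054)nt+O(1)=0.158nt+O(1),\]
which is false for large $t$.
\end{pf}

\begin{cor}\label{simultaneous}
For every transcendental real number $\xi$ and every $n\geq10^4$, we have
$\hl_n(\xi)<(2-10^{-7})/n$.
\end{cor}

\begin{pf}
Write $\lambda=\hl_n(\xi)$.  Badziahin and Schleischitz (\cite{BS},
Theorem~2.1) show that if $n\geq4$, $1\leq m<(n-1)/2$, and
$\lambda>1/(n-m)$, then
\[\hw_{n-m}(\xi)\geq\frac{(n-m)\lambda+n-2m-1}{1-m\lambda}.\]
The denominator is positive by the bound of Davenport and Schmidt, and
the numerator is greater than $n-2m$.

Assume that $\lambda\geq2(1-\kappa)/n$, where $\kappa=5\cdot10^{-8}$.
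Since $n\geq10^4$, we can choose the integer $m$ so that $\delta=1-2m/n$
lies between $1.5\cdot10^{-4}$ and $3.5\cdot10^{-4}$.  Then $n-2m>1$,
$(n-m)\lambda\geq(1+\delta)(1-\kappa)>1$, and
$1-m\lambda\leq\delta+\kappa$.  Therefore
\[\frac{\hw_{n-m}(\xi)}{n-m}\geq
\frac{2\delta}{(1+\delta)(\delta+\kappa)}
\geq2(1-\delta-\kappa/\delta)>1.999,\]
contrary to Theorem~\ref{main}.
\end{pf}

\begin{cor}\label{integers}
Let $\xi$ be a transcendental real number, and let $d>10^4$.  Then there
are infinitely many algebraic integers $\alpha$ of degree at most $d$
such that
\[|\xi-\alpha|\leq H(\alpha)^{-d/(2-10^{-7})},\]
where $H(\alpha)=H(P)$ for the minimal polynomial $P$ of $\alpha$.
\end{cor}

\begin{pf}
By Lemma~1 of \cite{DS}, if $\lambda>\hl_n(\xi)$, then there are
infinitely many algebraic integers $\alpha$ of degree at most $n+1$ with
$|\xi-\alpha|\ll H(\alpha)^{-1-1/\lambda}$.  Take $n=d-1$ and
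$\lambda=(2-10^{-7})/n$, and note that $1+1/\lambda>d/(2-10^{-7})$.
\end{pf}

\section{Further Remarks}

Vojta's inequality enters only through Theorem~\ref{tangent}, and
Theorem~\ref{pairs} does not depend on it.  Thus, Theorem~\ref{main}
holds unconditionally whenever $w_n(\xi)<26n$.  In the proof of
Corollary~\ref{simultaneous} we have $n-m>n/2$ and
$w_{n-m}(\xi)\leq w_n(\xi)$.  Both corollaries (the second with $d=n+1$)
therefore hold unconditionally whenever $w_n(\xi)\leq13n$.  To treat
every $\xi$ without Vojta's inequality, it would be enough to exclude the
pairs $(R,Q)$ of Theorem~\ref{pairs} by other means.

We have chosen the constants to keep the calculations short, and they can
certainly be improved.  However, Theorem~\ref{syzygy} produces relations
of low degree only when Lemma~\ref{liouville} is close to an equality.
For that reason, we do not expect the method to decide whether
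$\hw_n(\xi)\leq(1+o(1))n$ for all $\xi$, and we leave that question open.

\end{document}
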